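\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\RR}{\mathbf R}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}\newcommand{\PP}{\mathbf P}
\newcommand{\Ad}{\mathbf A}\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}\newcommand{\UU}{\mathcal U}
\newcommand{\DD}{\mathcal D}\newcommand{\MM}{\mathfrak M}
\newcommand{\dd}{\boldsymbol d}\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{POINTS OF BOUNDED HEIGHT ON HYPERSURFACES\\ OF SPLIT AND NON-SPLIT TORIC VARIETIES\\ OVER NUMBER FIELDS}
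\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Manin and Peyre for a smooth hypersurface of any smooth projective toric variety over any number field, provided that the singular locus of its equation in Cox coordinates has large codimension. The proof applies the circle method to all the universal torsors, in boxes of arbitrary shape. The rational points are equidistributed in the Brauer--Manin set, which can be strictly smaller than the set of adelic points.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a number field with absolute Galois group $\Gamma$, and let $X$ be a smooth projective toric variety over $k$. The torus need not be split, and its open orbit need not have a rational point. Denote by $D_1,\dots,D_n$ the invariant prime divisors of $\bar X=X_{\bar k}$ and by $x_1,\dots,x_n$ the Cox coordinates. Let $Y\subset X$ be a smooth hypersurface defined over $k$, with equation $F(x_1,\dots,x_n)=0$. We assume that $F$ has no linear term; otherwise $\bar Y$ is itself toric. For a polynomial $G$, we write $\rk G$ for the codimension of $\{\nabla G=0\}$ in affine $n$-space.

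Say that $i$ and $j$ belong to the same \emph{block} if $u(D_i)=u(D_j)$ for every $\Gamma$-invariant homomorphism $u:\Pic\bar X\to\RR$. For split $X$, this means that $D_i$ and $D_j$ are linearly equivalent. The \emph{type} of a monomial is the list $\dd=(d_I)$ of its degrees in the blocks $I$, and $|\dd|$ is its total degree. Write $F=\sum_{\dd\in\DD}F_{\dd}$, where the \emph{component} $F_{\dd}\neq0$ collects the monomials of type $\dd$. We suppose throughout that at least one of the following conditions holds:
\begin{itemize}
\item[(H1)] $\rk F_{\dd}>|\dd|^3\,2^{|\dd|+1}$ for some $\dd\in\DD$;
\item[(H2)] $\rk F>\sum_{\dd\in\DD}|\dd|\,2^{|\dd|+4}$;
\item[(H3)] $\rk F>\sum_{\dd\in\DD}|\dd|\,2^{|\dd|+2}$, and any two distinct types in $\DD$ differ in every block that occurs in $F$.
\end{itemize}
For an anticanonical height $H$ on $Y$ and an open set $U\subset Y$, put
\[ \mathcal N_U(B)=\#\{y\in U(k)\mid H(y)\leqslant B\}. \]
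We shall prove (Theorem~\ref{main}) that, for every sufficiently small dense open set $U$,
\[ \mathcal N_U(B)=C_H(Y)\,B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\big). \]
Here $\rho$ is the rank of $\Pic Y$, and $C_H(Y)$ is the constant of Peyre \cite{Pe1}, including the factor $\beta(Y)=\#H^1(k,\Pic\bar Y)$ of Batyrev and Tschinkel \cite{BT2}. We also prove equidistribution. In particular, the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation on $Y$.

For hypersurfaces of projective space, the formula comes from the theorems of Birch \cite{Bi} and Skinner \cite{Sk}; see \cite{Pe1,L}. Schindler \cite{S2} treated biprojective space over $\QQ$. The closest results are those of Mignot. In \cite{M1} he takes $k=\QQ$, the projective bundle $X=\PP(\OO^{\oplus a}\oplus\OO(1)^{\oplus b})$ over $\PP^r$, and $Y$ of bidegree $(d_1,d_2)$. He needs $d_1\geqslant2$ and $r\geqslant6d_1-3$. He also needs two loci containing $\{\nabla F=0\}$ to have codimension larger than a constant, for which he gives the bound $13d_2\,d\,2^d$, where $d=d_1+d_2$. For these varieties our only condition is
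\[ \rk F>8(d-1)2^d, \]
over any number field. For an arbitrary split $X$ of Picard rank two, $\rk F>56\,d\,2^d$ suffices.

In \cite{M2}, Mignot allows higher Picard rank, under a hypothesis on $F$ that is not directly comparable with ours. There $X$ is split over $\QQ$, its effective cone is generated by a basis of $\Pic X$, its primitive collections have at least six elements, and $-K_Y$ is semiample. Pieropan and Schindler \cite{PS} treat other split toric varieties over $\QQ$, for equations involving only one or two blocks. We make none of these assumptions. The non-split case also contains a phenomenon absent from these works: in \S\ref{examples} we give hypersurfaces satisfying (H2) that have $\beta(Y)=2$ and fail weak approximation.

We do not improve the exponential dependence on the degree. For projective space itself, (H3) asks for about four times Birch's bound. We also leave open whether a lower bound for $\rk F$ in terms of $\deg F$ alone is enough; (H1) is such a bound, but for one component. A lower bound for $\dim Y$ is not enough, by the counterexample of \cite{BT1}.

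Section 2 contains the geometry. In Section 3 we prove a Weyl inequality that holds for all boxes at once. In \cite{S2,M1,M2}, boxes with comparable sides and boxes with very unequal sides are treated separately, and the hyperbola method of Blomer and Br\"udern \cite{BB} is then applied. Here the variables to be held fixed are instead chosen according to how well the frequency can be approximated by elements of $k$. The idea of discarding degenerate fibres is Schindler's, and the use of a single component of $F$ appears in \cite{M2} and in the work of Flores Galiote and Yeon \cite{FY}. In Section 4 we apply the circle method, and in Section 5 we impose the coprimality conditions. In Section 6 we integrate over the ad\`ele classes of the N\'eron--Severi torus and sum over the torsors, following the formalism of Salberger \cite{Sa} and Peyre \cite{Pe2}.

\section{Preliminaries}

\subsection{Notation and first properties}

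Let $\ft$ be the space of $\Gamma$-invariant homomorphisms $u:\Pic\bar X\to\RR$. Write $u(I)$ for the common value of the $u(D_i)$ with $i\in I$. Then
\begin{equation}\label{weight}
\sum_I d_I\,u(I)=u(Y)\qquad(\dd\in\DD,\ u\in\ft).
\end{equation}
Call $u$ \emph{positive} if $u(I)>0$ for all $I$. Intersection with a power of an ample class gives such a $u$. Let $V=\bigoplus_IV_I$ be the affine space with coordinates $x_1,\dots,x_n$, and let $\nabla_I$ be the gradient along $V_I$.

By a \emph{system} we mean a finite family $\GG$ of polynomials without constant term, defined on a product of copies of the $V_I$ and homogeneous for the weights given by a positive $u$. Let $\cd\GG$ be the codimension of its zero set. Every component of that set contains the origin. The theorems on the dimension of intersections and of fibres therefore give the following rules.
\begin{itemize}
\item[(C1)] If $\GG$ lies in the linear span of $\GG_1\cup\dots\cup\GG_s$, then $\cd\GG\leqslant\sum_i\cd\GG_i$. In particular $\rk$ is subadditive.
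\item[(C2)] A linear substitution preserving weights does not increase $\cd$.
\item[(C3)] If $\GG_t$ depends polynomially on $t$, then $\cd\GG_0\leqslant\max_{t\neq0}\cd\GG_t$.
\end{itemize}

For ordinary forms the next lemma is due to Flores Galiote and Yeon \cite[Lemma 2.6]{FY}, extending a result of Yamagishi \cite[Theorem 5.1]{Y}. We need it with weights, so we give a proof.

\begin{lemma}\label{partial}
Let $G$ be a sum of components of $F$ that all have the same positive degree in the block $I$. Then $\rk G\leqslant2\cd(\nabla_IG)$.
\end{lemma}

\begin{proof}
Write $x=(y,z)$ with $y\in V_I$. Let $Z$ be an irreducible component of $\{\nabla_yG=0\}$ of codimension $c=\cd(\nabla_IG)$. It is stable under scaling of $y$. Hence its projection $Z'=\{z\mid(0,z)\in Z\}$ is closed, of codimension $c'\leqslant c$, and the fibres are cones.

By Euler's identity, $G$ vanishes on $Z$. The map $Z\to Z'$ is generically submersive, so differentiating along $Z$ shows that $\nabla_zG(y,z)$ annihilates the tangent space of $Z'$ at $z$. By continuity this holds at every point of $Z$ above the smooth locus of $Z'$. On each such fibre, the condition $\nabla_zG=0$ thus amounts to $c'$ equations vanishing at $y=0$. Therefore $\rk G\leqslant c+c'\leqslant2c$.
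\end{proof}

\subsection{Differences of $F$}

An \emph{ordering} is a total order on the blocks along which some positive $u$ is non-decreasing. Such a $u$ is called \emph{compatible} with it. Fix an ordering and a type $\dd\in\DD$, and put
\[ m=|\dd|\geqslant2,\qquad \nu=\max(m-1,2). \]
List the blocks as $I_1\leqslant\dots\leqslant I_m$, where each $I$ appears $d_I$ times. Call $a\in\{0,\dots,m-1\}$ \emph{admissible} if $u(I_1)+\dots+u(I_a)<u(I_m)$ for some compatible $u$. With $\Delta_hG(x)=G(x+h)-G(x)$, define for $0\leqslant a<l\leqslant m$ the system
\[ \GG_{a,l}=\Big(\prod_{a<i\leqslant m,\ i\neq l}\Delta_{h_i}\Big)\nabla_{I_l}F(x), \]
in the variables $x\in V$ and $h_i\in V_{I_i}$.

\begin{lemma}\label{codim}
For every ordering, the type $\dd$ can be chosen so that, for all admissible $a$ and all $l$,
\[ \cd\GG_{a,l}>\begin{cases}2\nu(a+1)(2^{m-a}+a)&\text{if }a\leqslant m-2,\\ 2\nu m(m-1)+8&\text{if }a=m-1.\end{cases} \]
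Moreover $\rk F>16$, and $\#I>d_I$ for every block $I$.
\end{lemma}

\begin{proof}
Under (H1), take the type given by the hypothesis. By \eqref{weight}, the system $\GG_{0,l}$ is independent of $x$, is multilinear in the $h_i$, and comes from $F_{\dd}$ alone. The substitution $h_i=y_{I_i}$ turns it into a non-zero multiple of $\nabla_{I_l}F_{\dd}(y)$. Also $\cd\GG_{a-1,l}\leqslant2\cd\GG_{a,l}$, by (C1) and (C2). Lemma~\ref{partial} now gives, for every $a$,
\[ \cd\GG_{a,l}\geqslant2^{-a-1}\rk F_{\dd}>m^32^{m-a}. \]
This implies the stated bounds, since $a\leqslant(m-2)2^{m-a}/4$ when $a\leqslant m-2$. It also gives $\rk F\geqslant\cd\GG_{m-1,m}>16$.

Now assume (H2) or (H3), so that $\rk F>16$ is clear. Let $b(\dd)$ be the summand in the hypothesis. Sort the types by their degree in the last block. By subadditivity, in one of the classes the sum of the components has rank larger than the sum of the $b(\dd)$. Repeat this within that class using the preceding block, and continue. We arrive at a type $\dd$ such that $\rk F^I>b(\dd)$ for every $I$, where $F^I$ is the sum of the components whose type agrees with $\dd$ in all blocks $I'\geqslant I$.

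Fix $a$ and $l$. Put $I=I_{a+1}$, and let $s$ be the number of $i>a$ with $I_i=I$. Let $F^{(j)}$ be the sum of the components that agree with $\dd$ in all blocks $I'>I$ and have degree $j$ in $I$. Thus $F^{(d_I)}=F^I$. Let $M$ be the number of $j\geqslant s$ with $F^{(j)}\neq0$. For $y\in V$ and scalars $z$ and $t$, substitute in $\GG_{a,l}$
\[ x_{I'}=\begin{cases}y_{I'}&(I'<I),\\ zy_I&(I'=I),\\ 0&(I'>I),\end{cases}\qquad h_i=\begin{cases}y_I&(I_i=I),\\ ty_{I_i}&(I_i>I).\end{cases} \]
A component contributes only if its degree in each $I'>I$ is at least $d_{I'}$. The lowest power of $t$ comes from the components for which equality holds in every such block. Dividing by that power and setting $t=0$ gives a non-zero multiple of
\[ \sum_{j\geqslant s}f_j(z)\,\nabla_{I_l}F^{(j)}(y). \]
Here $f_j$ is an iterated difference of a power of $z$, and has degree exactly $j-s$. By (C2) and (C3), this system has codimension at most $\cd\GG_{a,l}$ for every $z$. The $f_j$ are linearly independent, so $\nabla_{I_l}F^I$ is a linear combination of $M$ such systems. By (C1) and Lemma~\ref{partial},
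\[ \cd\GG_{a,l}>b(\dd)/(2M). \]

If $F^{(j)}\neq0$, then \eqref{weight} gives $(j-s)u(I)\leqslant u(I_1)+\dots+u(I_a)$ for every compatible $u$. Hence $M\leqslant a+1$, and $M=1$ if $a$ is admissible and $I=I_m$. Under (H3) we have $M=1$ also when $I<I_m$, since a type is determined by its degree in $I_m$.

The case $a=m-1$ now follows from $m2^{m+1}\geqslant2\nu m(m-1)+8$. For $a\leqslant m-2$ one checks, using $2^{m-a}\geqslant4$, that
\[ (a+1)^2(2^{m-a}+a)\leqslant\tfrac72\,2^m,\qquad(a+1)(2^{m-a}+a)\leqslant2^m+2. \]
The first inequality settles (H2). The second settles (H3) for $m\geqslant3$, since $(m-1)(2^m+2)\leqslant m2^m$. The case $m=2$, $a=0$ is immediate.

Finally, $\rk F_{\dd}>2m$ in all cases. If $d_I>0$, Lemma~\ref{partial} gives $\rk F_{\dd}\leqslant2\#I$, whence $\#I>m\geqslant d_I$.
\end{proof}

From now on, each ordering comes with a type chosen in this way.

\subsection{Universal torsors, heights and measures}\label{heights}

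Let $T$ be the $k$-torus with character group $\Pic\bar X$. By \cite{Co}, $\bar X$ is the quotient of an open set $V^\circ\subset V$ by a free action of $T$, which acts on $x_i$ through $[D_i]$. The complement of $V^\circ$ is a union of coordinate subspaces of codimension at least two. Let $E$ be the \'etale $k$-algebra attached to the $\Gamma$-set $\{D_1,\dots,D_n\}$. We give $V$ the $k$-structure for which $V(k)=E$. Each $V_I(k)$ is then a product of some of the fields composing $E$.

\begin{lemma}\label{torsor}
The variety $Y$ is geometrically integral, $\Pic\bar Y=\Pic\bar X$, and the effective cone of $\bar Y$ is generated by the $[D_i]$. Every universal torsor $\pi:Y_0\to Y$ is equivariantly isomorphic to $\{F=0\}\cap V^\circ$, after $F$ and the variables have been rescaled so that $F$ is defined over $k$. The gradient of $F$ does not vanish on $V^\circ$.
\end{lemma}

\begin{proof}
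Since $\rk F\geqslant5$, the graded ring $\bar k[x]/(F)$ is a normal domain, regular in codimension three. It is factorial by \cite[XI, 3.14]{G} and \cite[10.3]{Fo}. Moreover $F\notin(x_i,x_j)$, as otherwise $\rk F\leqslant4$. So $\{F=0\}\setminus V^\circ$ has codimension at least two in $\{F=0\}$. It follows that $\{F=0\}\cap V^\circ$ has trivial Picard group, and that its ring of functions is $\bar k[x]/(F)$, whose units are constant. By \cite[2.1.1]{CS}, it is a universal torsor over $\bar Y$ and $\Pic\bar Y=\Pic\bar X$. Sections of line bundles on $\bar Y$ are polynomials in the $x_i$, which gives the effective cone.

Let $Y_0$ be a universal torsor over $k$. By Hilbert's Theorem 90, $\pi^*D_i$ has an equation defined over the field of definition of $D_i$. Choose one in each $\Gamma$-orbit and take its conjugates. These functions are scalar multiples of the Cox coordinates, and they define the required embedding $Y_0\to V$. Finally, $\nabla F$ is non-zero on $Y_0$ because $Y$ is smooth, and is non-zero off $\{F=0\}$ by Euler's identity.
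\end{proof}

Put $\chi=[-K_Y]=\sum_i[D_i]-[Y]$. By \eqref{weight} and Lemma~\ref{codim},
\begin{equation}\label{big}
u(\chi)=\sum_I(\#I-d_I)\,u(I),\qquad\text{with all }\#I-d_I>0.
\end{equation}
So $\chi$ lies in the interior of the effective cone.

Fix an adelic metric on $\omega_Y^{-1}$ that is Lipschitz at the archimedean places, locally constant at the finite places, and given by a model at almost all places. Let $H$ be the associated height. The heights of \cite{M1} are of this kind.

Let $\Ad=k_\infty\times\Ad_f$ be the ring of ad\`eles. Let $\psi$ be the character of $\Ad/k$ equal to $\exp(2\pi i\Tr)$ on $k_\infty$, and give each $k_v$ its self-dual measure. The metric defines measures $\tau_{Y,v}$ on $Y(k_v)$ as in \cite{Pe1}. Let $\omega=dx/dF$ be the Leray form on $Y_0$, taken with respect to a $k$-basis of $V$, and let $\omega_T$ be an invariant form of top degree on $T$. Put $\lambda_v=L_v(1,\Pic\bar Y)$ for finite $v$ and $\lambda_v=1$ otherwise. Put also $L^*=\lim_{s\to1}(s-1)^\rho L(s,\Pic\bar Y)$. The Tamagawa measures of $Y$, $T$ and $Y_0$ are
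\[ \tau_Y=L^*\prod_v\lambda_v^{-1}\tau_{Y,v},\qquad\tau_T=\frac1{L^*}\prod_v\lambda_v|\omega_T|_v,\qquad\tau_0=\prod_v|\omega|_v. \]
The last product converges by Lemma~\ref{local} below, and hence so does the first.

For $x\in Y_0(k_v)$ write $\omega(x)=\pi^*\eta(x)\wedge\omega_T$, with $\eta(x)$ in the fibre of $\omega_Y$ at $\pi(x)$. Define $h=\prod_v\|\eta\|_v$ on $Y_0(\Ad)$. Since $T$ acts on $\omega$ through $\chi$, we have $h(sx)=|\chi(s)|\,h(x)$. On $Y_0(k)$ we have $h=H\circ\pi$. Fubini's theorem at each place gives
\begin{equation}\label{fubini}
\int_{Y_0(\Ad)}\frac{\Phi}{h}\,d\tau_0=\int_{\pi(Y_0(\Ad))}\Big(\int_{T(\Ad)}\Phi(sx)\,d\tau_T(s)\Big)d\tau_Y.
\end{equation}

\subsection{Examples}\label{examples}

\emph{Picard rank two.} Let $X$ be split of Picard rank two. By \cite{K}, in a suitable basis each $[D_i]$ is $(1,0)$ or $(a,1)$ with $a\geqslant0$. Let $Y$ have class $(d_1,d_2)$, and put $d=d_1+d_2$. A type is determined by the positive integers $a$ that occur in it, counted with multiplicity. If these form a partition of $j$, then $|\dd|=d-j$. The sum in (H2) is therefore at most
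\[ 16\,d\,2^d\prod_{i\geqslant1}(1-2^{-i})^{-1}<56\,d\,2^d. \]
In \cite{M1} one has $a\in\{0,1\}$, and the types are $(d_1-j,j,d_2-j)$. These differ in every block, and the sum in (H3) is at most $\sum_{m=2}^dm2^{m+2}=8(d-1)2^d$.

\medskip
\emph{Weil restrictions.} By Lemma~\ref{torsor}, $\rk F$ is at least the codimension of $V\setminus V^\circ$. If $X=R_{K/k}\PP^{s-1}$, there is a single block. So (H3) holds for every smooth hypersurface of total degree $d\geqslant2$ once $s>d\,2^{d+2}$.

\medskip
\emph{A non-trivial Brauer group.} Let $X_1$ be a smooth projective equivariant compactification of the norm one torus of $\QQ(i,\sqrt2)/\QQ$. Then $\Br X_1/\Br\QQ=H^1(\QQ,\Pic\bar X_1)=\ZZ/2\ZZ$, and the non-trivial class $b$ is not constant on $X_1(\QQ_2)$; see \cite[\S11.6]{V}. Write $X_1$ as the quotient of $V$ by $T$ with respect to an ample class. Let $X_N\supset X_1$ be the quotient of $V^N$ with respect to the same class. It is a smooth projective toric variety with the same Picard module, so $b$ extends to it. Its unstable locus has codimension at least $2N$.

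Fix a large multiple of the ample class. The possible types do not depend on $N$. So for large $N$, every smooth member $Y\subset X_N$ of this class satisfies (H2) and has $\beta(Y)=2$. Now take $y_0\in X_1(\QQ)$ and $y_1\in X_1(\QQ_2)$ at which $b$ has different $2$-adic values. Choose a member over $\QQ_2$ through both points that is smooth at $y_1$. By Bertini's theorem, it can be approximated by a smooth member $Y$ over $\QQ$ through $y_0$. Then $Y(\QQ)\neq\emptyset$ and $b$ is not constant on $Y(\QQ_2)$, so $Y$ fails weak approximation.

\section{First step}

In Sections 3 to 5 we fix a universal torsor $Y_0$ and a lattice $L=t^{-1}\OO_E$, where $t$ is a positive integer. Put $\OO=\OO_k$ and $\kappa=[k:\QQ]$. We multiply $F$ by an integer so that its coefficients in a $\ZZ$-basis of $L$ lie in $\OO$; this does not change $\tau_0$. On $k_\infty$ and $V(k_\infty)$, let $|\cdot|$ be the largest modulus of a conjugate. For $z\in k_\infty$, let $\|z\|$ be the distance from $z$ to the inverse different $\OO^\vee$.

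For $u\in\ft$ put
\[ P_I=e^{u(I)/\kappa},\qquad p=\min_IP_I,\qquad Q=e^{u(Y)/\kappa},\qquad\Pi=\prod_IP_I^{\kappa\#I}, \]
and write $x/P=(x_I/P_I)_I$. Thus $F(x)=QF(x/P)$ and $\Pi Q^{-\kappa}=e^{u(\chi)}$. Implied constants never depend on $u$. The letters $\delta$ and $C$ denote small and large positive constants, which may change from one statement to the next.

In Sections 3 and 4 we assume $p\geqslant2$, and we choose one of the finitely many orderings compatible with $u$. Writing $P_i=P_{I_i}$, we have $P_1\leqslant\dots\leqslant P_m$ and $P_1\cdots P_m=Q$.

\subsection{The exceptional set}

For $a\leqslant m-2$, let $Z_{a,l}$ be the zero set of $\GG_{a,l}$. For $a=m-1$ we use a slightly larger set. Consider the $\Gamma$-orbits in $I_m$ that contain some $j$ with $\partial F/\partial x_j(x)\neq0$. Let $Z_{m-1,m}$ be the set of $x$ for which these orbits have at most $8$ elements in total. Its codimension is at least $\cd\GG_{m-1,m}-8$. Put
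\[ g_a=4\nu(a+1)2^{m-a-1}\quad(a\leqslant m-2),\qquad g_{m-1}=0. \]
By Lemma~\ref{codim}, $Z_{a,l}$ has codimension greater than $g_a+4\nu(1+\dots+a)$ for every admissible $a$.

For $0\leqslant i\leqslant m-1$ write $x_{[i]}=(x_I)_{I<I_{i+1}}$, and consider the following condition.
\begin{itemize}
\item[$(*_i)$] For all admissible $a\geqslant i$ and all $l$, the fibre of $Z_{a,l}$ above $x_{[i]}$ has codimension greater than $g_a+4\nu\sum_{i<j\leqslant a}j$.
\end{itemize}
The empty set has infinite codimension. Let $\UU\subset V$ be the set where all the $(*_i)$ hold. It is constructible, and it is dense because a generic fibre has codimension at least that of $Z_{a,l}$. It is stable under $T$ and $\Gamma$, and membership in it depends only on $x_{[m-1]}$.

\begin{lemma}\label{chain}
If $x_{[i]}$ satisfies $(*_i)$, then its extensions $x_{[i+1]}$ that violate $(*_{i+1})$ have codimension greater than $4\nu(i+1)$.
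\end{lemma}

\begin{proof}
Otherwise, for some $a$ and $l$, the fibres of $Z_{a,l}$ would have codimension at most $g_a+4\nu\sum_{i+1<j\leqslant a}j$ above a set of extensions of codimension at most $4\nu(i+1)$. Adding the two codimensions contradicts $(*_i)$.
\end{proof}

\subsection{Geometry of numbers}

\begin{lemma}\label{grid}
Let $Z$ belong to a fixed constructible family of subsets of a product of spaces $V_I$, and suppose that $Z$ has codimension at least $g$. In any product of balls of radii at least $A\geqslant1$, the proportion of lattice points lying in $Z$ is $O(A^{-\kappa g})$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem and induction, a variety of dimension $s$ and bounded degree has $O(N^s)$ points in a product of $N$-element sets. Choose $k$-coordinates, and cover the lattice points by such products with $N\asymp A^\kappa$.
\end{proof}

The next lemma is a multilinear form of Davenport's shrinking lemma \cite[Lemma 12.6]{D}, in the asymmetric version of Schindler \cite[Lemma 3.1]{S1}. Let $\Theta:\ZZ^{n_1}\times\dots\times\ZZ^{n_s}\to\RR$ be multilinear, and let $\Theta_l(h)\in\RR^{n_l}$ be its vector of coefficients as a form in $h_l$. For $A\in[1,\infty)^s$ put
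\[ \varrho_l(A)=\prod_{i\neq l}A_i^{-n_i}\cdot\#\big\{(h_i)_{i\neq l}\ \big|\ |h_i|\leqslant A_i,\ \operatorname{dist}(\Theta_l(h),\ZZ^{n_l})\leqslant A_l^{-1}\big\}. \]
In this definition and in the following proof, norms are Euclidean.

\begin{lemma}\label{shrink}
Let $1\leqslant A_0\leqslant\min_iA_i$. Let $A^{(l)}$ have $l$-th entry $A_1\cdots A_s/A_0^{s-1}$ and all other entries equal to $A_0$. Then $\varrho_s(A)\ll\sum_l\varrho_l(A^{(l)})$, with a constant depending only on the $n_i$.
\end{lemma}

\begin{proof}
We may assume $s\geqslant2$. For a lattice $\Lambda$ with successive minima $\mu_j$, and any $z>0$, one has the classical estimate
\begin{equation}\label{theta}
\#\{v\in\Lambda\mid|v|\leqslant z\}\asymp\sum_{v\in\Lambda}e^{-\pi|v|^2/z^2}\asymp\prod_j\max(1,z/\mu_j).
\end{equation}
Put $G(A)=\prod_iA_i^{-n_i}\sum_h\exp\big(2\pi i\Theta(h)-\pi\sum_i|h_i|^2/A_i^2\big)$. Poisson summation in $h_l$ gives
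\[ G(A)=\prod_{i\neq l}A_i^{-n_i}\sum_{(h_i)_{i\neq l}}\ \sum_{b\in\ZZ^{n_l}}\exp\Big(-\pi\sum_{i\neq l}\frac{|h_i|^2}{A_i^2}-\pi A_l^2|\Theta_l(h)-b|^2\Big). \]
Fix $i\neq l$ and all the variables except $h_i$ and $b$. The remaining sum is the theta series of the lattice of vectors $(h_i/A_i,\,A_l(\Theta_l(h)-b))$. By \eqref{theta}, either Gaussian factor may be replaced by the indicator function of a unit ball without changing the order of magnitude. Doing this for each $i$ in turn shows that $G(A)\asymp\varrho_l(A)$ for every $l$.

Now replace $(A_i,A_l)$ by $(zA_i,A_l/z)$. By \eqref{theta}, each inner sum, with its normalising factor, becomes comparable to a fixed multiple of $z^{-n_i}\prod_j\max(1,z/\mu_j)$. This is a convex function of $\log z$. Its value at $z=1$ is therefore at most the sum of its values at $z=A_0/A_i$ and $z=A_l/A_0$. So $G(A)\ll G(A')+G(A'')$, where $(A_i,A_l)$ has been replaced by $(A_0,A_iA_l/A_0)$ in $A'$ and by $(A_iA_l/A_0,A_0)$ in $A''$. Applying this $s-1$ times proves the lemma.
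\end{proof}

\subsection{A Weyl inequality}

Let $W$ be a smooth function on $V(k_\infty)$ supported in a fixed bounded set. Let $\|W\|$ be its $C^\ell$ norm, for a sufficiently large fixed $\ell$. For a function $\varphi$ on $L$ and $\alpha\in k_\infty/\OO^\vee$, put
\[ S(\alpha)=\sum_{x\in L\cap\UU}W(x/P)\,\varphi(x)\,\psi(\alpha F(x)). \]
The major arcs are
\[ \MM(R)=\{\alpha\mid\|q\alpha\|\leqslant R/Q\text{ for some }q\in\OO\text{ with }0<|q|\leqslant R\}. \]
Multiplication by $q$ preserves the Haar probability measure on $k_\infty/\OO^\vee$. Hence $\MM(R)$ has measure $O(R^{2\kappa}Q^{-\kappa})$.

\begin{prop}\label{weyl}
There is $\delta\in(0,1/3]$ with the following property. Let $1\leqslant R\leqslant Q^{1/2}$, let $\fa$ be an ideal of $\OO_E$ of index $\Nm\fa\leqslant R^{(4+\delta)\kappa}$, and let $\varphi$ be a character of $L/\fa L$. Then, for $\alpha\notin\MM(R)$,
\[ S(\alpha)\ll\|W\|\,\Pi\,R^{-(4+\delta)\kappa}. \]
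\end{prop}

\begin{proof}
We may suppose that $\|W\|=1$ and that $R$ is large. For a small $\eps>0$, put $R_0=R^{(1-2\eps)/\nu}$. Since $P_m\geqslant Q^{1/m}\geqslant R^{2/m}$ and $2\nu>m$, we have
\[ R_0\leqslant R^{1/2},\qquad R_0^{m-1}\leqslant R^{1-2\eps},\qquad P_m\geqslant R^\eps R_0. \]
Let $a\geqslant0$ be the largest integer with $P_1\cdots P_a\leqslant R_0$. Then $a\leqslant m-1$, $a$ is admissible, and
\begin{equation}\label{sides}
P_{i+1}>R_0^{1/(i+1)}\qquad(a\leqslant i<m).
\end{equation}

We first remove the conditions $(*_i)$ with $i>a$. Let $i\geqslant a$. By Lemmas~\ref{chain} and~\ref{grid} and by \eqref{sides}, the points that satisfy $(*_i)$ but not $(*_{i+1})$ form a proportion
\[ \ll P_{i+1}^{-\kappa(4\nu(i+1)+1)}\leqslant R_0^{-\kappa(4\nu+1/m)}. \]
At this cost we keep only $(*_0),\dots,(*_a)$, which are conditions on $x_{[a]}$. Fix an $x_{[a]}$ satisfying them. Let $s$ be the sum over the other variables, divided by $\prod_{I\geqslant I_{a+1}}P_I^{\kappa\#I}$. For $\eps$ and $\delta$ small, it is enough to prove that
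\begin{equation}\label{goal}
s\ll R_0^{-\kappa(4\nu+2^{1-m})}.
\end{equation}

Put $\Psi(x,h)=\Delta_{h_{a+1}}\cdots\Delta_{h_m}F(x)$. Give each variable from $V_I$ the size $P_I$. Every monomial of $\Psi$ has size $Q$ and contains a coordinate of each $h_i$. Its remaining factors therefore have total size $P_1\cdots P_a\leqslant R_0$. Call an index $i>a$ \emph{long} if $P_i>R_0$; the index $m$ is long. It follows that $\Psi$ is linear in $h_i$ for every long $i$, and does not involve $x_I$ when $P_I>R_0$.

We shall use summation by parts in the following form. Suppose that translating $x$ by $w\in L\cap V_{I_m}$ multiplies the oscillating factor of a sum such as $s$ by $e^{2\pi i\theta}$, with $\theta$ independent of $x_{I_m}$. Then $\ell$ summations by parts bound the normalised sum over $x_{I_m}$ by
\begin{equation}\label{parts}
O\Big(\Big(\frac{|w|}{P_m\operatorname{dist}(\theta,\ZZ)}\Big)^{\ell}\Big).
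\end{equation}

\emph{First case: $a\leqslant m-2$.} Apply Weyl differencing along $V_{I_{a+1}},\dots,V_{I_{m-1}}$. This bounds $|s|^{2^{m-a-1}}$ by a constant times an average, over lattice points $|h_i|\ll P_i$, of moduli of normalised sums with phase $\alpha\Delta_{h_{a+1}}\cdots\Delta_{h_{m-1}}F(x)$. Their weights are products of translates of $W$ and $\overline W$. The character $\varphi$ has disappeared, since there is at least one differencing step.

Let $\Theta=\Tr(\alpha\Psi)$. For fixed $x$ and fixed $h_i$ with $i$ not long, regard $\Theta$ as a multilinear form in the long variables, written in $\ZZ$-bases. By \eqref{parts}, up to an arbitrarily large negative power of $R$, only those $(x,h)$ contribute for which $\Theta_m(h)$ is within $R^\eps/P_m$ of an integer vector. Apply Lemma~\ref{shrink} with $A_0=R_0$, with $A_m=R^{-\eps}P_m$, and with $A_i\asymp P_i$ for the other long $i$. Then average over the fixed variables. We are left to bound, for each long $l$, the proportion of $(x,(h_i)_{i\neq l})$ with $|x_I|\ll P_I$ and $|h_i|\ll\min(P_i,R_0)$ such that $\Theta_l(h)$ is within $O(R^\eps R_1/Q)$ of an integer vector. Here
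\[ R_1=P_1\cdots P_a\prod_{i>a,\ i\neq l}\min(P_i,R_0)\leqslant R_0^{m-1}\leqslant R^{1-2\eps}. \]

For such a point, let $q\in\OO$ be the value of $\Psi$ when $h_l$ is a basis vector $w$ of $L\cap V_{I_l}$. The description of the monomials of $\Psi$ gives $|q|\ll R_1$. Evaluating $\Theta$ at $h_l=\xi w$, with $\xi$ running over a $\ZZ$-basis of $\OO$, gives $\|q\alpha\|\ll R^\eps R_1/Q$. As $\alpha\notin\MM(R)$ and $R$ is large, we must have $q=0$. So the point lies in the fibre of $Z_{a,l}$ above $x_{[a]}$, which has codimension at least $g_a+1$ by $(*_a)$. By \eqref{sides}, all the variables range over balls of radius $\gg R_0^{1/(a+1)}$. Lemma~\ref{grid} gives
\[ |s|^{2^{m-a-1}}\ll R_0^{-\kappa(g_a+1)/(a+1)}. \]
Since $a+1\leqslant2^a$, this implies \eqref{goal}.

\emph{Second case: $a=m-1$.} Now $\Psi$ is a linear form in $h_m$ whose coefficients depend only on $x_{[m-1]}$. The fibre of $Z_{m-1,m}$ is therefore empty or the whole space, and by $(*_{m-1})$ it is empty. So $\Psi$ is non-zero on some fields $K\subset V_{I_m}(k)$, factors of $E$, whose degrees over $k$ add up to at least $9$.

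The fractional ideal $\fa L\cap K$ has a $\ZZ$-basis of vectors of length $O((\Nm\fa_K)^{1/[K:\QQ]})$, where $\fa_K$ is the component of $\fa$ in $K$. Since $\prod_K\Nm\fa_K=\Nm\fa$, there is $v\in\fa L\cap V_{I_m}$ with
\[ q=\Psi(x,v)\neq0,\qquad|v|\ll(\Nm\fa)^{1/(9\kappa)}\leqslant R^{13/27}. \]
We have $|q|\ll R_0|v|\ll R^{53/54}$. Hence $\|q\alpha\|>R/Q\geqslant R^{1/2}/P_m$. For some $\xi$ in a $\ZZ$-basis of $\OO$, the number $\Tr(\alpha q\xi)$ is then at distance $\gg R^{1/2}/P_m$ from $\ZZ$. Translation by $w=\xi v$ preserves $\varphi$, so \eqref{parts} gives $s\ll R^{-\ell/54}$. This proves \eqref{goal}.
\end{proof}

\section{Second step}

We now estimate
\[ N(W,\varphi)=\sum_{x\in L\cap\UU,\ F(x)=0}W(x/P)\varphi(x)=\int_{k_\infty/\OO^\vee}S(\alpha)\,d\alpha. \]

\subsection{The minor arcs}

We divide $k_\infty/\OO^\vee$ into $\MM(1)$ and one piece for each power of two $R\leqslant Q^{1/2}$. This piece is $\MM(2R)\setminus\MM(R)$, except for the largest $R$, where it is the whole complement of $\MM(R)$. In every case it has measure $O(R^{2\kappa}Q^{-\kappa})$.

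\begin{lemma}\label{ideal}
Let $\fa\subset\OO_E$ be an ideal such that $\fa L$ contains some $x\in E^\times$ with $x/P$ in a fixed bounded set. Then
\[ N(W,\mathbf 1_{\fa L})\ll\|W\|\,e^{u(\chi)}(\Nm\fa)^{-1/2-\delta}. \]
\end{lemma}

\begin{proof}
For each factor $K\subset V_I(k)$, the non-zero elements of $\fa L\cap K$ have length $\gg(\Nm\fa_K)^{1/[K:\QQ]}$, and this quantity is $O(P_I)$ by hypothesis. So $S(\alpha)$ has $O(\Pi/\Nm\fa)$ non-zero terms. Moreover $\mathbf 1_{\fa L}$ is an average of characters of $L/\fa L$. With $\delta$ as in Proposition~\ref{weyl}, we obtain
\[ S(\alpha)\ll\|W\|\,\Pi\min\big((\Nm\fa)^{-1},R^{-(4+\delta)\kappa}\big)\qquad(\alpha\notin\MM(R)). \]
Summing over the pieces gives $O\big(\|W\|\,\Pi Q^{-\kappa}(\Nm\fa)^{-1+2/(4+\delta)}\big)$.
\end{proof}

For the rest of this section, $\varphi$ is a function on $L/ML$ with $|\varphi|\leqslant1$, where $M$ is a positive integer. Expand $\varphi$ in characters. Use Proposition~\ref{weyl} if $M^n\leqslant R^4$, and the trivial bound otherwise. For $1\leqslant R\leqslant Q^{1/2}$ this gives
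\begin{equation}\label{pointwise}
S(\alpha)\ll\|W\|M^C\,\Pi R^{-4\kappa}\qquad(\alpha\notin\MM(R)),
\end{equation}
and consequently
\begin{equation}\label{minor}
\int_{\alpha\notin\MM(R)}|S(\alpha)|\,d\alpha\ll\|W\|M^Ce^{u(\chi)}R^{-2\kappa}.
\end{equation}

\subsection{The major arcs}

A hat denotes closure in the finite ad\`eles. For $\beta\in k_\infty$ and $\gamma\in\Ad_f$, put
\[ J_\infty(\beta)=\int_{V(k_\infty)}W(x)\psi(\beta F(x))\,dx,\qquad J_f(\gamma)=\int_{\widehat L}\varphi(x)\psi(\gamma F(x))\,dx. \]
The singular integral and the singular series are
\[ J(W)=\int_{Y_0(k_\infty)}W\,|\omega|,\qquad\mathfrak S(\varphi)=\int_{\Ad_f}J_f(\gamma)\,d\gamma. \]

\begin{lemma}\label{series}
Let $\fq=\{q\in\OO\mid q\gamma\in\widehat{\OO^\vee}\}$. Then $J_f(\gamma)\ll M^C(\Nm\fq)^{-4}$. In particular $\mathfrak S(\varphi)$ converges absolutely, and the $\gamma$ with $\Nm\fq>z$ contribute $O(M^C/z)$.
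\end{lemma}

\begin{proof}
Since $J_f$ is periodic modulo $\widehat{\OO^\vee}$, we may assume $\gamma\in k$. Fix $W$ of integral $1$, and let $u$ tend to infinity along a compatible ray. By Lemma~\ref{grid}, $S(-\gamma)/\Pi$ tends to $J_f(\gamma)$. If $R^\kappa<\Nm\fq$, then $-\gamma\notin\MM(R)$ once $Q$ is large. The bound therefore follows from \eqref{pointwise}. For the last assertion, note that at most $\Nm\fq$ classes $\gamma$ have a given $\fq$.
\end{proof}

Let $\|W\|_{\rm Lip}$ be the sum of $\sup|W|$ and the Lipschitz constant of $W$.

\begin{prop}\label{circle}
If $W$ is Lipschitz and supported in a fixed compact subset of $V^\circ(k_\infty)$, then
\[ N(W,\varphi)=e^{u(\chi)}\big(J(W)\mathfrak S(\varphi)+O(\|W\|_{\rm Lip}M^Cp^{-\delta})\big). \]
\end{prop}

\begin{proof}
Suppose first that $W$ is smooth; we prove the formula with $\|W\|$ in the error term. By \eqref{minor} with $R=1$, we may assume that $p$ is large. Take $R=p^\eps$ with $\eps$ small, and recall that $Q\geqslant p^2$. Regard $S$ as a function on $\Ad/k$, invariant under $\widehat{\OO^\vee}$. Let $\MM'\subset\Ad$ be the set of $(\beta,\gamma)$ such that $|\beta|\leqslant R^\kappa/Q$ and $q\gamma\in\widehat{\OO^\vee}$ for some $q\in\OO$ with $0<|q|\leqslant R$.

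For such $q$ we have $|1/q|\leqslant R^{\kappa-1}$. So the image of $\MM'$ in $\Ad/k$ contains the preimage of $\MM(R)$. The set $\MM'$ also injects into $\Ad/k$. Indeed, a difference $z\in k^\times$ of two of its points would give a non-zero element $qq'z\in\OO^\vee$ of size at most $2R^{\kappa+2}/Q$, which is impossible.

For $(\beta,\gamma)\in\MM'$, the function $\varphi(x)\psi(\gamma F(x))$ is periodic modulo an integer at most $MR^\kappa$. The function $W(y)\psi(Q\beta F(y))$ has Lipschitz norm $O(\|W\|R^\kappa)$. The points outside $\UU$ form a proportion $O(1/p)$. Comparing sums with integrals, we get
\[ S(\beta,\gamma)=\Pi\big(J_\infty(Q\beta)J_f(\gamma)+O(\|W\|MR^C/p)\big). \]
The measure of $\MM'$ is $O(R^CQ^{-\kappa})$, so the error term is acceptable.

The map $F$ is a submersion on $V^\circ(k_\infty)$. Hence the push-forward of $W\,dx$ is a smooth function, with value $J(W)$ at $0$. Therefore $J_\infty(\beta)\ll\|W\|(1+|\beta|)^{-\kappa-1}$ and $\int J_\infty(\beta)\,d\beta=J(W)$. By Minkowski's theorem, every $\gamma$ not occurring in $\MM'$ has $\Nm\fq\gg R^\kappa$. Lemma~\ref{series} and \eqref{minor} now give the formula.

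If $W$ is only Lipschitz, smooth it at a small scale $\eta$. The new function has $C^\ell$ norm $O(\|W\|_{\rm Lip}\eta^{-\ell})$. It differs from $W$ by at most $\eta\|W\|_{\rm Lip}W_0$, for a fixed smooth $W_0\geqslant0$ with compact support in $V^\circ(k_\infty)$. Take $\eta$ to be a small multiple of $p^{-\delta'}$, with $\delta'>0$ small.
\end{proof}

\section{Third step}

It remains to impose the coprimality conditions, and to replace $\UU$ by an arbitrarily small open set. For a compact open set $\Omega_\fp\subset L_\fp$, put
\[ \sigma_\fp(\Omega_\fp)=\int_{k_\fp}\int_{\Omega_\fp}\psi(\gamma F(x))\,dx\,d\gamma. \]
If a periodic function $\varphi$ is the indicator function of a product of such sets, then $\mathfrak S(\varphi)$ is the product of the $\sigma_\fp$. If $\Omega_\fp\subset V^\circ(k_\fp)$, Fourier inversion shows that $\sigma_\fp(\Omega_\fp)$ is the volume of $\Omega_\fp\cap Y_0(k_\fp)$ for $|\omega|_\fp$.

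\begin{lemma}\label{local}
Let $Z\subset\{F=0\}$ be a closed subset defined over $k$ and containing $\{\nabla F=0\}$. Suppose that it has codimension at least $c$ in $\{F=0\}$, where $c\in\{1,2\}$. Then, for almost all $\fp$,
\[ \sigma_\fp(L_\fp)=1+O(\Nm\fp^{-3}),\qquad\sigma_\fp(\{x\in L_\fp\mid x\bmod\fp\in Z\})\ll\Nm\fp^{-c}. \]
\end{lemma}

\begin{proof}
By Lemma~\ref{series} with $\varphi=1$, the inner integral defining $\sigma_\fp(L_\fp)$ is $O(\Nm\fp^{-4j})$ when $\gamma$ has denominator $\fp^j$. This proves the first estimate. The terms with $j\leqslant1$ show in the same way that $F$ has $\Nm\fp^{n-1}(1+O(\Nm\fp^{-3}))$ zeros modulo $\fp$. Of these, $O(\Nm\fp^{n-1-c})$ lie in $Z$, and the others are non-singular. By Hensel's lemma, the points that do not reduce into $Z$ contribute $1+O(\Nm\fp^{-c})$ to $\sigma_\fp(L_\fp)$. The second estimate follows by subtraction.
\end{proof}

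Let $Y_0'\subset Y_0$ be a dense open set on which no coordinate vanishes and which is contained in $\UU$ for every ordering. Such sets exist. Indeed, $F$ is irreducible and involves the block $I_m$, whereas $\UU$ is the preimage of a dense constructible set of values of $x_{[m-1]}$.

\begin{prop}\label{boxes}
Fix $\Omega=\prod_\fp\Omega_\fp$, where $\Omega_\fp\subset V^\circ(k_\fp)$ is compact open and equals $V^\circ(\OO_\fp)$ for almost all $\fp$. Let $W$ be as in Proposition~\ref{circle}. Then, for all $u\in\ft$,
\[ \sum_{x\in Y_0'(k)\cap\Omega}W(x/P)=e^{u(\chi)}\Big(\int_{Y_0(\Ad)}W\otimes\mathbf 1_\Omega\,d\tau_0+O(\|W\|_{\rm Lip}\,p^{-\delta})\Big). \]
The sum vanishes unless $p\gg1$.
\end{prop}

\begin{proof}
Choose $L$ with $\Omega\subset\widehat L$, and normalise $\|W\|_{\rm Lip}=1$. Each $x_I$ is a non-zero lattice vector, which proves the last assertion. If $1\ll p<2$, we add a fixed positive vector to $u$ and rescale $W$. So we may assume $p\geqslant2$. Let $W_0\geqslant|W|$ be a fixed smooth function with compact support in $V^\circ(k_\infty)$.

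Put $Z=\{F=0\}\setminus Y_0'$. Apply Proposition~\ref{circle} and Lemma~\ref{local} to the condition $x\bmod\fp\in Z$, where $\Nm\fp$ is of the order of a small power of $p$. This gives
\begin{equation}\label{thin}
\sum_{x\in L\cap\UU\cap Z}W_0(x/P)\ll e^{u(\chi)}p^{-\delta}.
\end{equation}

Let $\Sigma$ be a sufficiently large finite set of primes. For a squarefree ideal $\fb\subset\OO$ prime to $\Sigma$, let $\varphi_\fb$ be the indicator function of those $x\in L$ that lie in $\Omega_\fp$ for $\fp\in\Sigma$ and outside $\Omega_\fp$ for $\fp\mid\fb$. Its period is $O(\Nm\fb)$, and $\mathbf 1_\Omega=\sum_\fb\mu(\fb)\varphi_\fb$ on $L\cap E^\times$. Let $z\geqslant1$. By Proposition~\ref{circle} and \eqref{thin}, the terms with $\Nm\fb\leqslant z$ contribute
\[ e^{u(\chi)}\Big(J(W)\sum_{\Nm\fb\leqslant z}\mu(\fb)\mathfrak S(\varphi_\fb)+O(z^Cp^{-\delta})\Big). \]
Lemma~\ref{local}, applied to $\{F=0\}\setminus V^\circ$, gives $\sigma_\fp(L_\fp\setminus\Omega_\fp)\ll\Nm\fp^{-2}$. The sum over $\fb$ is therefore $\prod_\fp\sigma_\fp(\Omega_\fp)+O(z^{-1/2})$, which yields the main term.

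Suppose now that $\varphi_\fb(x)=1$ and $\fp\mid\fb$. At least two geometric coordinates of $x$ vanish modulo $\fp$. So the product of the primes of $\OO_E$ above $\fp$ that divide $x$ has index at least $\Nm\fp^2$. Hence $x\in\fa L$ for one of $O_\eps(\Nm\fb^\eps)$ ideals $\fa$, depending only on $\fb$, with $\Nm\fa\geqslant\Nm\fb^2$. By Lemma~\ref{ideal} applied to $W_0$, the terms with $\Nm\fb>z$ contribute
\[ \ll e^{u(\chi)}\sum_{\Nm\fb>z}\Nm\fb^{-1-2\delta+\eps}\ll e^{u(\chi)}z^{-\delta}. \]
Take $z$ to be a small power of $p$.
\end{proof}

\section{Conclusion and interpretation of the constants}

Let $\Br_1Y$ be the algebraic Brauer group of $Y$, and let $\mathrm{Sha}(T)$ be the kernel of $H^1(k,T)\to\prod_vH^1(k_v,T)$. We use two classical results.

The first is the descent theorem of Colliot-Th\'el\`ene and Sansuc (\cite{CS}; see \cite[\S6.1]{Sko}). Only finitely many universal torsors $Y_0$ have an adelic point, and $Y(\Ad)^{\Br_1}$ is the union of their open images $\pi(Y_0(\Ad))$. When universal torsors exist, they form a principal homogeneous set under $H^1(k,T)$. So each point of this union lies in exactly $\#\mathrm{Sha}(T)$ of the images, and each point of $Y(k)$ lifts to a rational point of exactly one torsor.

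The second is Ono's formula \cite{O}. Identify $\ft$ with $\operatorname{Hom}((\Pic\bar Y)^\Gamma,\RR)$, and normalise $du$ by the dual lattice. Let $T(\Ad)^1$ be the kernel of the map $T(\Ad)\to\ft$ given by $s\mapsto(\lambda\mapsto\log|\lambda(s)|)$. Write $\tau_T=du\,dc$, with $dc$ a Haar measure on $T(\Ad)^1$. Then $T(\Ad)^1/T(k)$ is compact, of volume
\begin{equation}\label{ono}
\tau(T)=\beta(Y)/\#\mathrm{Sha}(T).
\end{equation}

If $Y(\Ad)=\emptyset$ there is nothing to prove. Otherwise $\Pic Y=(\Pic\bar Y)^\Gamma$. By Lemma~\ref{torsor}, the dual of the effective cone is $\ft^+=\{u\mid u(I)\geqslant0\text{ for all }I\}$, and so
\[ \alpha(Y)=\frac1{(\rho-1)!}\int_{\ft^+}e^{-u(\chi)}\,du. \]
The sets $\UU$ are stable under $T$ and $\Gamma$. Hence there is a dense open set $U_0\subset Y$ such that $\pi^{-1}(U_0)$ can serve as $Y_0'$ in each of the finitely many torsors above. Let $U\subset U_0$ be dense and open. By a \emph{test function} we mean the product of a Lipschitz function on $Y(k_\infty)$ and a locally constant function on $Y(\Ad_f)$.

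\subsection{The contribution of one torsor}

\begin{prop}\label{one}
Suppose that $Y_0(\Ad)\neq\emptyset$, and let $g$ be a test function. The sum of $g(y)$ over all $y\in U(k)\cap\pi(Y_0(k))$ with $H(y)\leqslant B$ is
\[ \alpha(Y)\,\tau(T)\Big(\int_{\pi(Y_0(\Ad))}g\,d\tau_Y\Big)B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\big). \]
\end{prop}

\begin{proof}
We may assume $g\geqslant0$. We first construct a compactly supported function $\Phi=\prod_v\Phi_v\geqslant0$ on $Y_0(\Ad)$, smooth at the archimedean places and locally constant at the others, such that
\begin{equation}\label{unit}
\int_{T(\Ad)}\Phi(s^{-1}x)\,d\tau_T(s)=1\qquad(x\in Y_0(\Ad)).
\end{equation}
For almost all $v$, take the indicator function of $Y_0(\OO_v)$. This set surjects onto $Y(k_v)$ by Lang's theorem and Hensel's lemma, and $T(\OO_v)$ has volume $1$. At each remaining place, $\pi(Y_0(k_v))$ is open and closed, hence compact. So some compactly supported function, smooth or locally constant, has positive integral along every non-empty fibre. We divide it by that integral, and finally adjust by a constant.

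Let $a(u)\in T(k_\infty)$ be the point at which each character $\lambda$ takes the value $e^{u(\lambda)/\kappa}$. It maps to $u\in\ft$, and it acts on $V_I(k_\infty)$ as multiplication by $P_I$. Put $Y_0'=\pi^{-1}(U)$. By \eqref{unit} and unfolding, the sum to be estimated equals
\[ \int_{T(\Ad)^1/T(k)}\int_\ft\ \sum_{x\in Y_0'(k)}\Phi_{c,u}(a(u)^{-1}x)\,du\,dc, \]
where
\[ \Phi_{c,u}(x)=\Phi(c^{-1}x)\,g(\pi(x))\,\mathbf 1\big[h(x)\leqslant Be^{-u(\chi)}\big]. \]

We may let $c$ range over a relatively compact set. Then only finitely many functions occur as the finite part of $\Phi(c^{-1}x)g(\pi(x))$. We split their supports into finitely many sets $\Omega\cap Y_0(\Ad_f)$, with $\Omega$ as in Proposition~\ref{boxes}, on which these functions and the finite part of $h$ are constant. The archimedean parts extend to uniformly Lipschitz functions supported in a fixed compact subset of $V^\circ(k_\infty)$.

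Next we bound the last factor of $\Phi_{c,u}$ above and below by functions of $h$ with Lipschitz constant $O(1/\eta)$, which differ only on an interval of length $\eta$. By \eqref{fubini} and the relation $h(sx)=|\chi(s)|h(x)$, this changes the integral by $O(\eta)$. Take $\eta=\min(1,p^{-\delta/2})$. Both $\tau_0$ and $h$ are invariant under $c$. So, with a smaller $\delta$, Proposition~\ref{boxes} shows that the inner sum is
\begin{equation}\label{inner}
e^{u(\chi)}\Big(\int_{h\leqslant Be^{-u(\chi)}}\Phi\cdot(g\circ\pi)\,d\tau_0+O(p^{-\delta})\Big).
\end{equation}

The inner sum vanishes unless $u(I)\geqslant-C$ for all $I$ and $u(\chi)\leqslant\log B+C$. By \eqref{big}, $|u|\ll\log B$ in this region. For each block $I$, the integral of $e^{u(\chi)-\delta u(I)/\kappa}$ over the region is $O(B(\log B)^{\rho-2})$. Indeed, if the linear forms $u(\chi)$ and $u(I)$ are independent, take them as two of the coordinates. If they are not, they are positively proportional and we save a power of $B$. This bounds the error term in \eqref{inner}. It also bounds the contribution of $u\notin\ft^+$, where $p<1$.

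For the main term we integrate first over $u\in\ft^+$. Since $h\asymp1$ on the support of $\Phi$,
\begin{align*}
\int_{\substack{u\in\ft^+\\ u(\chi)\leqslant\log(B/h)}}e^{u(\chi)}du&=\alpha(Y)\int_0^{\log(B/h)}t^{\rho-1}e^t\,dt\\
&=\alpha(Y)\frac Bh(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\big).
\end{align*}
The proposition follows from \eqref{fubini} and \eqref{unit}.
\end{proof}

\subsection{Conclusion}

Sum Proposition~\ref{one} over the universal torsors. Each rational point is counted once, while the images $\pi(Y_0(\Ad))$ cover $Y(\Ad)^{\Br_1}$ exactly $\#\mathrm{Sha}(T)$ times. By \eqref{ono}, the leading coefficient is
\[ \alpha(Y)\beta(Y)\int_{Y(\Ad)^{\Br_1}}g\,d\tau_Y. \]
The set $Y(\Ad)^{\Br_1}$ is open and $\tau_Y$ has full support, so $Y(k)$ is dense in it. The closure of $Y(k)$ is contained in $Y(\Ad)^{\Br}$, so this set equals $Y(\Ad)^{\Br_1}$. This completes the proof of our main result.

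\begin{thm}\label{main}
Let $k$ be a number field and $X$ a smooth projective toric variety over $k$, not necessarily split. Let $Y\subset X$ be a smooth hypersurface whose equation has no linear term and satisfies {\rm(H1)}, {\rm(H2)} or {\rm(H3)}. Let $\rho$ be the rank of $\Pic Y$. There is a dense open set $U_0\subset Y$ such that, for every dense open $U\subset U_0$, every anticanonical height $H$ as in \S\ref{heights} and every test function $g$,
\[ \sum_{\substack{y\in U(k)\\ H(y)\leqslant B}}g(y)=\alpha(Y)\beta(Y)\Big(\int_{Y(\Ad)^{\Br}}g\,d\tau_Y\Big)B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\big) \]
as $B\to\infty$. In particular $Y(k)$ is dense in $Y(\Ad)^{\Br}$, and
\[ \mathcal N_U(B)=C_H(Y)\,B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\big), \]
where $C_H(Y)=\alpha(Y)\beta(Y)\tau_Y(Y(\Ad)^{\Br})$ is Peyre's constant.
\end{thm}

\end{document}
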